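\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\GD}{\Gamma_D}
\newcommand{\GN}{\Gamma_N}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\WF}{\operatorname{WF}_A}

\begin{document}

\title{The Calder\'on problem with disjoint data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Calder\'on problem when voltages are applied on one open subset of the boundary and currents are measured on another, disjoint from the first. On manifolds of dimension $\geq 3$ with connected boundary, such data determine a conformally real analytic metric and potential up to the natural gauge. The same statement for smooth metrics is false. For smooth potentials in the Euclidean ball we obtain a sharp criterion: two connected sets at positive distance give uniqueness if and only if their closed convex hulls intersect. The proofs use conformal invariance and quotients of solutions in which the unknown factors cancel.
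\end{abstract}

\maketitle

\section{Introduction}

\subsection{Calder\'on problem}
Let $(M,g)$ be a compact connected Riemannian $n$-manifold with smooth boundary, let $q\in C^\infty(M)$ be real valued, and put $P=-\Delta_g+q$. We always assume that $0$ is not a Dirichlet eigenvalue of $P$, and call $(M,g,q)$ a \emph{triple}. Write $u^f$ for the solution of $Pu=0$ with $u|_{\p M}=f$. The Dirichlet-to-Neumann map (DN map) is the symmetric, density valued operator
\[
\Lambda f=\p_\nu u^f\,dS_g,
\]
where $\nu$ is the outer unit normal. Given nonempty open sets $\GD,\GN\subset\p M$, the \emph{data} of the triple are the numbers
\[
\langle\Lambda f,h\rangle,\qquad f\in C_c^\infty(\GD),\quad h\in C_c^\infty(\GN).
\]
For $n\geq3$, much is known when the two sets overlap.
\begin{itemize}
\item[(a)] In a Euclidean domain, $q$ is determined if the sets are neighborhoods of the back and front faces seen from a point outside the convex hull \cite{KSU}. In a ball any common patch suffices \cite{Is}.
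\item[(b)] A common patch determines a real analytic metric \cite{LaU,LTU}, and also a real analytic metric and potential up to gauge \cite{CLLT}.
\item[(c)] Recent preprints establish uniqueness for smooth metrics from a common patch \cite{OAI}, and for smooth potentials on a known manifold \cite{CJLT}.
\end{itemize}

We consider the case $\GD\cap\GN=\emptyset$, which is among the open questions in the survey \cite{KS}. The data then have a smooth kernel, so there is no symbol from which to read the coefficients at the boundary. In the plane, uniqueness is known for sets made of arcs that alternate along the boundary \cite{IUY}. For the wave equation see \cite{LO}.

\subsection{Conformal invariance}
Let $n\geq3$. A positive function $c\in C^\infty(M)$ defines the \emph{gauge transformation}
\[
(g,q)_c=\big(c^{\frac4{n-2}}g,\ c^{-\frac{n+2}{n-2}}Pc\big).
\]
The new operator is $u\mapsto c^{-\frac{n+2}{n-2}}P(cu)$, and its DN map is
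\begin{equation}\label{gauge}
f\mapsto c\,\Lambda(cf)-fc\,\p_\nu c\,dS_g .
\end{equation}
Disjoint data do not see the last term. They are therefore unchanged if
\begin{equation}\label{kappa}
c|_{\GD}=\kappa,\qquad c|_{\GN}=\kappa^{-1}\qquad\text{for a constant }\kappa>0.
\end{equation}
Daud\'e, Kamran and Nicoleau \cite{DKN1,DKN2} identified this conformal obstruction. They also found counterexamples beyond it, on cylinders where $\GD$ and $\GN$ lie on different boundary components. Their work leaves open whether the gauge is the only obstruction when the boundary is connected.

A gauge transformation divides all solutions by the same function, so it leaves their quotients unchanged. Lassas, Liimatainen and Salo \cite{LLS} used such quotients as coordinates, called $Z$-coordinates, to solve the Calder\'on problem for the conformal Laplacian on locally conformally real analytic manifolds. This idea is our starting point.

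\subsection{Inverse problem with disjoint data}
Our first result answers the question on connected boundaries. The answer depends on the regularity class.

\begin{Theorem}\label{thm_manifold}
Let $n\geq3$.
\begin{itemize}
\item[(a)] Let $(M_j,g_j,q_j)$, $j=1,2$, be conformally real analytic triples with connected boundaries. Let $\GD,\GN$ be disjoint nonempty open sets common to both boundaries. The data agree if and only if there are a diffeomorphism $F:M_1\to M_2$ and a positive $c\in C^\infty(M_1)$ such that
\begin{equation}\label{equiv}
(g_1,q_1)=(F^*g_2,F^*q_2)_c,
\end{equation}
$F$ is the identity on $\GD\cup\GN$, and \eqref{kappa} holds.
\item[(b)] Let $B\subset\R^n$ be the unit ball, let $\GD,\GN\subset\p B$ be spherical caps with disjoint closures, and let $\lambda\in\R$. There are smooth metrics $g_1,g_2$ such that the triples $(\overline B,g_j,-\lambda)$ have the same data, but \eqref{equiv} fails for every $F$ and $c$.
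\end{itemize}
\end{Theorem}

For smooth coefficients the position of the two sets thus matters. In the ball we can say exactly how.

\begin{Theorem}\label{thm_ball}
Let $n\geq2$, and let $\GD,\GN\subset\p B$ be nonempty connected open sets with disjoint closures. The following are equivalent.
\begin{itemize}
\item[(i)] Any two potentials $q_1,q_2\in C^\infty(\overline B)$ for which $-\Delta+q_1$ and $-\Delta+q_2$ have the same data are equal.
\item[(ii)] The convex hulls of $\overline{\GD}$ and $\overline{\GN}$ in $\R^n$ intersect.
\end{itemize}
\end{Theorem}

The potentials are not assumed to agree on or near the boundary. To our knowledge this is the first such uniqueness result for sets at positive distance when $n\geq3$. When $n=2$, condition (ii) never holds. By the Riemann mapping theorem, uniqueness then fails for any two arcs with disjoint closures on the boundary of any smooth bounded simply connected planar domain. We do not obtain a criterion for disconnected sets, or for other domains when $n\geq3$.

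\subsection{Conformally real analytic triples}
\begin{Definition}
A triple $(M,g,q)$ is \emph{conformally real analytic} if, for some positive $c\in C^\infty(M)$ and some real analytic structure on $M$ compatible with the smooth one, $(g,q)_c$ is real analytic up to the boundary.
\end{Definition}

Neither $c$ nor the analytic structure is part of the data. In Theorem \ref{thm_manifold}(a) the sets $\GD,\GN$ are identified only as smooth manifolds, and the remaining parts of the boundaries are not identified at all.

\subsection{Outline of proof}
There are three arguments.

1. Quotients of Neumann data give $Z$-coordinates on the boundary. With them we run the continuation argument of \cite{LTU,LLS} along the boundary, before anything is known about the metric. This recovers the boundary and the full DN map up to gauge (Section \ref{sec_boundary}). A second continuation recovers the interior (Section \ref{sec_interior}).

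2. In the ball we send one point of each set to an end of an infinite half-cylinder. The quotient of the leading coefficients of a solution at the two ends is determined by the data, and it yields the integrals of $q$ over all two-spheres meeting both sets (Section \ref{sec_spheres}). This step draws on the logarithmic weights of \cite{KSU}, the reflection of \cite{Is}, the two-plane integrals of \cite{GU} and the concentration of spherical harmonics as in \cite{We}. We invert the resulting transform by analytic microlocal analysis, in the manner of \cite{BQ} (Section \ref{sec_proofs}).

3. The counterexamples are potentials depending only on the axial variable of the same half-cylinder. They adapt the isospectral examples of \cite{DKN1,DKN2}. Here the ends of the cylinder are conformally points, which is why the boundary is connected.

\medskip\noindent
{\bf Example.} Let $n=3$. The caps $\{x_3>\eps\}$ and $\{x_3<-\eps\}$ cover almost all of $\p B$, but they do not give uniqueness. Arbitrarily thin neighborhoods of the disjoint semicircles $\{x_2=0,\ x_3\geq0\}$ and $\{x_1=0,\ x_3\leq0\}$ do, since both convex hulls contain the origin.

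\section{Boundary determination}\label{sec_boundary}

Assume that the data agree in Theorem \ref{thm_manifold}(a). After gauge transformations both triples are real analytic, and by \eqref{gauge}
\begin{equation}\label{data}
\langle\Lambda_1f,h\rangle=\langle\Lambda_2(\beta f),\alpha h\rangle,
\qquad f\in C_c^\infty(\GD),\ h\in C_c^\infty(\GN),
\end{equation}
with smooth positive functions $\alpha$ on $\GN$ and $\beta$ on $\GD$. Fix a connected component $D$ of $\GD$. The goal of this section is the following.

\begin{Proposition}\label{prop_boundary}
There is a real analytic diffeomorphism $\p M_1\to\p M_2$ that is the identity on $\GD\cup\GN$. If it is used to identify the boundaries, then
\[
\Lambda_1f=\gamma\Lambda_2(\gamma f)+mf,\qquad f\in C^\infty(\p M_1).
\]
Here $\gamma$ is a positive real analytic function, $m$ is a real analytic density, and $\gamma=\tau\beta$ on $D$ for a constant $\tau>0$.
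\end{Proposition}

We use two classical results.
\begin{itemize}
\item If the triple is real analytic, a smooth local solution of $Pu=0$ is real analytic in the interior. It is real analytic up to the boundary wherever its Dirichlet data are \cite{MN}.
\item The map $f\mapsto\p_\nu u^f$ is a classical pseudodifferential operator with principal symbol $|\xi|_g$. If $n\geq3$ and $q=0$ near $\p M$, then the full symbol of $\Lambda$ determines the Taylor series of $g$ at $\p M$ in boundary normal coordinates \cite{LeU}. The symbol depends only on the coefficients near $\p M$.
\end{itemize}

\subsection{$Z$-coordinates}
Let $X$ be either $\p M$ or $\Int M$; we will need both cases. Define a function on $X$ by
\[
e^f=\p_\nu u^f\quad\text{if }X=\p M,\qquad e^f=u^f\quad\text{if }X=\Int M.
\]
For $x\notin\supp f$ we have $e^f(x)=\int_{\p M}K(x,y)f(y)\,dS(y)$. In terms of the Dirichlet Green's function $G$, the kernel $K$ is $-\p_{\nu_x}\p_{\nu_y}G$ in the first case and $-\p_{\nu_y}G$ in the second. In the first case $K$ is symmetric, and the form of the principal symbol gives
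\begin{equation}\label{blowup}
|K(x,y)|\to\infty\qquad\text{as }y\to x.
\end{equation}
For a real analytic triple, $e^f$ is real analytic on $X\setminus\supp f$ and $K(x,\cdot)$ is real analytic on $\p M\setminus\{x\}$.

Let $D'\subset\p M$ be nonempty and open, let $x\in X\setminus\overline{D'}$, and put $d=\dim X$. For $f_0,\dots,f_d\in C_c^\infty(D')$ consider
\[
Z=\big(e^{f_1}/e^{f_0},\dots,e^{f_d}/e^{f_0}\big).
\]
This is a real analytic chart at $x$ if $e^{f_0}(x)\neq0$ and the $1$-jets of $e^{f_0},\dots,e^{f_d}$ at $x$ are independent. The condition says that a certain polynomial in $(f_0,\dots,f_d)$ is nonzero. By Lemma \ref{density} the polynomial is not identically zero. Since a product of two such polynomials is not identically zero either, we can impose the condition on two manifolds at once. Below, $Z_1$ is built on $M_1$ from the $f_l$, and $Z_2$ is built on $M_2$ from the $\beta f_l$.

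\begin{Lemma}\label{structures}
The analytic structures of $\p M_1$ and $\p M_2$ agree on $\GD\cup\GN$, and $\alpha,\beta$ are real analytic.
\end{Lemma}

\begin{proof}
Let $x\in\GN$ and $D'\Subset\GD$. For $f\in C_c^\infty(D')$, \eqref{data} says that
\begin{equation}\label{onGN}
e_1^f\,dS_1=\alpha\,e_2^{\beta f}\,dS_2\qquad\text{on }\GN.
\end{equation}
Choose the $f_l$ so that $Z_1$ and $Z_2$ are both charts at $x$. The factor $\alpha\,dS_2/dS_1$ cancels in the quotients, so $Z_1=Z_2$ near $x$. Thus the two structures share a chart at $x$. Taking $f=f_0$ in \eqref{onGN} shows that $\alpha$ is real analytic. Since the DN maps are symmetric, the same argument applies to $\GD$ and $\beta$.
\end{proof}

\subsection{Continuation}
Let $X_j=\p M_j$ for both $j$, or $X_j=\Int M_j$ for both $j$. Put $\rho=\beta\,dS_2/dS_1$ on $D$. We say that $x_1\in X_1$ \emph{matches} $x_2\in X_2$ if, for some $\sigma\neq0$,
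\begin{equation}\label{match}
K_1(x_1,y)=\sigma\rho(y)K_2(x_2,y),\qquad y\in D\setminus\{x_1,x_2\}.
\end{equation}
Both sides are real analytic in $y$ by Lemma \ref{structures}, and $D\setminus\{x_1,x_2\}$ is connected since $n\geq3$. Hence, for any nonempty open $D'\Subset D\setminus\{x_1,x_2\}$, condition \eqref{match} is equivalent to
\begin{equation}\label{match2}
e_1^f(x_1)=\sigma\,e_2^{\beta f}(x_2),\qquad f\in C_c^\infty(D').
\end{equation}
By Lemma \ref{density}, both sides are nonzero functionals of $f$, and a point of either manifold has at most one match. Proportionality of nonzero functionals passes to limits, so the matching pairs form a closed subset of $X_1\times X_2$.

Let $\mathcal U\subset X_1$ be the set of points near which some local real analytic diffeomorphism sends each point to its match. These local maps define an injective local diffeomorphism $F:\mathcal U\to X_2$. By \eqref{match2}, the factor $\sigma$ is a real analytic function on $\mathcal U$ without zeros.

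\begin{Lemma}\label{continuation}
If $p_k\in\mathcal U$, $p_k\to x_1\in X_1$ and $F(p_k)\to x_2\in X_2$, then $x_1\in\mathcal U$.
\end{Lemma}

\begin{proof}
The points $x_1$ and $x_2$ match. Take $D'$ as above, and choose $f_l\in C_c^\infty(D')$ so that $Z_j$ is a chart at $x_j$ for $j=1,2$. Matching points have the same coordinates. So $\Phi=Z_2^{-1}\circ Z_1$ is defined on a connected neighborhood $U$ of $x_1$, and $\Phi=F$ near $p_k$ for large $k$. For each $f\in C_c^\infty(D')$, the identity
\[
e_1^f/e_1^{f_0}=\big(e_2^{\beta f}/e_2^{\beta f_0}\big)\circ\Phi
\]
holds near such a $p_k$, and hence on $U$ by analyticity. Thus every $x\in U$ matches $\Phi(x)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_boundary}]
Take $X_j=\p M_j$. By \eqref{onGN} and Lemma \ref{structures} we have $\GN\subset\mathcal U$, with $F=\mathrm{Id}$ and $\sigma>0$ there. Lemma \ref{continuation} and compactness show that $\mathcal U$ is closed. Since the boundaries are connected, $F$ is a diffeomorphism of $\p M_1$ onto $\p M_2$, and $\sigma>0$ everywhere.

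For $x\in D$, \eqref{match} and \eqref{blowup} force $F(x)=x$. A different choice of the component $D$ gives a real analytic map that agrees with $F$ on $\GN$, and so everywhere. Thus $F=\mathrm{Id}$ on $\GD$. We identify the boundaries by $F$.

If $x,y\in D$ are distinct and close, then $K_2(x,y)\neq0$, and the symmetry of the kernels gives $\sigma(x)\rho(y)=\sigma(y)\rho(x)$. Therefore $\sigma=\tau^2\rho$ on $D$ for a constant $\tau>0$. With $s=\sigma/\tau$ we get
\[
K_1(x,y)=s(x)s(y)K_2(x,y)
\]
for $y\in D\setminus\{x\}$, and then for all $y\neq x$ by analyticity.

Set $\gamma=s\,dS_1/dS_2$, so that $\gamma=\tau\beta$ on $D$. The kernel of $\Lambda_1-\gamma\Lambda_2\gamma$ is supported on the diagonal. This operator is thus a differential operator of order at most one. Its symbol of order one is both linear and even in $\xi$, so it vanishes. Hence the operator is multiplication by the density $m=\Lambda_1(1)-\gamma\Lambda_2(\gamma)$, which is real analytic by \cite{MN}.
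\end{proof}

\section{Determination in the interior}\label{sec_interior}

We now have full data up to gauge. What remains is essentially the theorem of \cite{CLLT}, which builds on \cite{LLS}. We include the short argument.

\begin{proof}[Proof of Theorem \ref{thm_manifold}(a)]
Sufficiency follows from \eqref{gauge}. For necessity we continue with the real analytic triples of Section \ref{sec_boundary}. The Cauchy--Kovalevskaya theorem gives positive real analytic solutions of $P_jw_j=0$ near the boundary with Cauchy data
\[
w_1=1,\quad \p_\nu w_1\,dS_1=m,\qquad w_2=\gamma,\quad \p_\nu w_2=0.
\]
Extend them from smaller collars to positive smooth functions on $M_j$. By \eqref{gauge} and Proposition \ref{prop_boundary}, the pairs $(g_j,q_j)_{w_j}$ have the same DN map. Near the boundary their potentials vanish and their metrics are real analytic. By \cite{LeU}, boundary normal coordinates define a real analytic isometry $F_0:C_1\to C_2$ of open collars for these metrics, and $F_0$ fixes the boundary. Uniqueness in the Cauchy problem gives
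\[
u_1^f/w_1=\big(u_2^{\gamma f}/w_2\big)\circ F_0\qquad\text{in }C_1 .
\]

Now take $X_j=\Int M_j$. Since $\gamma=\tau\beta$ on $D$, the last identity shows that $C_1\setminus\p M_1\subset\mathcal U$, with $F=F_0$ and $\tau/\sigma=(w_2\circ F_0)/w_1$ there. By injectivity, $F$ maps $\mathcal U\setminus C_1$ into the compact set $M_2\setminus C_2$. Lemma \ref{continuation} then gives $\mathcal U=\Int M_1$. Together $F$ and $F_0$ form an injective local diffeomorphism $M_1\to M_2$ whose image is open and closed. With $c=\tau/\sigma$, equation \eqref{equiv} holds in $C_1$, and hence everywhere by analyticity.

Undoing the initial gauge transformations, we obtain \eqref{equiv} for the original triples with a new $c$. Equality of their data and \eqref{gauge} give $(c(x)c(y)-1)K_2(x,y)=0$ on $\GN\times\GD$. By Lemma \ref{density}, $K_2(x,\cdot)$ does not vanish on any open set. So $c(x)c(y)=1$, which is \eqref{kappa}.
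\end{proof}

\begin{Remark}
Proposition \ref{prop_boundary} uses analyticity only near the boundary. Suppose that $q_1=q_2=0$ and that the metrics are real analytic only there. Let $w$ be the $g_2$-harmonic extension of $\gamma$. The DN maps of $g_1$ and $w^{4/(n-2)}g_2$ differ by a multiplication operator and annihilate constants, so they are equal. The theorem of \cite{OAI} then makes these two metrics isometric. We do not use this elsewhere.
\end{Remark}

\section{Integrals over spheres agree}\label{sec_spheres}

From now on the metric is Euclidean. Spheres are round and may pass through infinity, so planes are included. Under a M\"obius map $\phi$ a potential pulls back to $|\phi'|^2q\circ\phi$. Integrals of potentials over two-spheres are therefore M\"obius invariant. We extend potentials continuously from $\overline B$ to $\R^n$ by
\[
q(x)=|x|^{-4}q(x/|x|^2),\qquad |x|>1.
\]
When $B$ is mapped to the half-space $\{x_n>0\}$, this becomes the even extension in $x_n$, and it is $O(|x|^{-4})$ at infinity.

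\begin{Proposition}\label{prop_spheres}
Let $n\geq3$, let $\GD,\GN\subset\p B$ be disjoint, and suppose that $q_1,q_2\in C^\infty(\overline B)$ have the same data. Then
\[
\int_\Sigma(q_1-q_2)\,dA=0
\]
for every two-sphere $\Sigma$ that meets both $\GD$ and $\GN$.
\end{Proposition}

\subsection{The half-cylinder}\label{sec_cylinder}
Let $n\geq2$ and let $a,b\in\p B$ be distinct. Put $t(x)=\log(|x-a|/|x-b|)$. There is a M\"obius map of the form $x\mapsto e^{t}\omega$, $|\omega|=1$, that takes $B$ to the upper half-space, $a$ to $0$ and $b$ to $\infty$. It identifies $\overline B\setminus\{a,b\}$ conformally with $\R\times S_+$, where $S_+\subset S^{n-1}$ is the closed upper hemisphere. The substitution
\[
u=|\nabla t|^{\frac{n-2}2}v,\qquad q=|\nabla t|^2V,\qquad
|\nabla t|=\frac{|a-b|}{|x-a||x-b|},
\]
turns $(-\Delta+q)u=0$ into
\begin{equation}\label{cyl}
(-\p_t^2+A^2+V)v=0,\qquad A^2=-\Delta_{S^{n-1}}+\tfrac{(n-2)^2}{4}.
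\end{equation}
It also preserves the quadratic forms on functions with compact support in the interior. We have $|V|\leq Ce^{-2|t|}$.

The Dirichlet eigenspaces of $A$ on $S_+$ are the spaces $\mathcal H_k$, $k\geq1$, of spherical harmonics of degree $k$ that are odd in $\omega_n$. The eigenvalues are $\mu_k=k+\frac{n-2}2$. We write $\Pi_k$ for the orthogonal projection onto $\mathcal H_k$ and $\|\cdot\|$ for the norm of $L^2(S_+)$. Recall that $\p_n|_{x_n=0}$ maps the odd homogeneous harmonic polynomials of degree $k$ isomorphically onto the homogeneous polynomials of degree $k-1$ on $\R^{n-1}$.

\subsection{Leading coefficients at the two ends}
Let $n\geq3$, $a\in\GN$ and $b\in\GD$. Let $\mathcal E_k$ be the space of complex distributions on $\p B$ supported at $b$ and of order less than $k$. For $f\in\mathcal E_k$, the solution $u^f(x)=\langle f,K(x,\cdot)\rangle$ is smooth on $\overline B\setminus\{b\}$ and vanishes on $\p B\setminus\{b\}$. The data determine $\p_\nu u^f|_{\GN}$. Let $v^f$ be the corresponding solution of \eqref{cyl}, and define
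\[
\mathcal F_k=\{f\in\mathcal E_k:\ \p_\nu u^f(x)=O(|x-a|^{k-1})\text{ as }x\to a\}.
\]
This imposes $\dim\mathcal E_{k-1}$ linear conditions, so
\begin{equation}\label{dim}
\dim\mathcal F_k\geq\dim\mathcal E_k-\dim\mathcal E_{k-1}=\dim\mathcal H_k.
\end{equation}

\begin{Lemma}\label{ends}
For $f\in\mathcal F_k$ the uniform limits
\[
Y^\pm f=\lim_{t\to\pm\infty}e^{-\mu_kt}v^f(t,\cdot)
\]
exist and belong to $\mathcal H_k$. The space $\mathcal F_k$ and both maps $Y^\pm$ are determined by the data.
\end{Lemma}

\begin{proof}
Near $a$ use the coordinate $x=e^t\omega$. The function $|x|^{-(n-2)/2}v^f$ is smooth up to $\{x_n=0\}$, vanishes there, and solves a Schr\"odinger equation with a smooth potential. Its lowest nonzero homogeneous Taylor term at $0$, if there is one, is an odd harmonic polynomial. Since $f\in\mathcal F_k$, the degree of that term is at least $k$. The term of degree $k$, possibly zero, is therefore $|x|^kY^-f$ with $Y^-f\in\mathcal H_k$. It is determined by the term of degree $k-1$ of the Neumann data.

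Near $b$ use $z=e^{-t}\omega$. In the ball, the bound $|G_q(x,y)|\leq C|x-y|^{2-n}$ and the identity $G_q-G_0=-G_0qG_q$ give $|G_q-G_0|\leq C|x-y|^{3-n}$. Let $\tilde G$ be the transform of $G_q$ to the $z$ half-space. Then $\eps^{n-2}\tilde G(\eps z,\eps z')$ converges as $\eps\to0$ to the Green's function of $-\Delta$ in the half-space. Schauder estimates in each variable make the convergence $C^\infty$ off the diagonal, up to the boundary.

The function $\tilde u=|z|^{-(n-2)/2}v^f$ is a combination of tangential derivatives of order less than $k$ of $\p_{z_n'}\tilde G(z,z')$ at $z'=0$. The coefficients depend only on $f$. Hence
\[
\eps^{n+k-2}\tilde u(\eps z)\to p(\p_1,\dots,\p_{n-1})\big(z_n|z|^{-n}\big),
\]
where $p$ is homogeneous of degree $k-1$ and depends only on the top order part of $f$. The limit is harmonic, odd in $z_n$ and homogeneous of degree $2-n-k$, so its restriction to $S_+$ lies in $\mathcal H_k$. With $\eps=e^{-t}$ and $z=\omega$, the left side equals $e^{-\mu_kt}v^f$. Thus $Y^+f$ exists and does not depend on $q$.
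\end{proof}

The correspondence between $f$ and the solution involves the unknown Taylor coefficients of $q$ at $b$. We eliminate $f$ by taking the quotient of the two maps.

\begin{Lemma}\label{quotient}
For large $k$ the map $Y^-:\mathcal F_k\to\mathcal H_k$ is invertible, and $T_k=Y^+(Y^-)^{-1}$ satisfies
\[
2\mu_k(T_k-I)=\Pi_k\overline V\,\Pi_k+O(k^{-1}),\qquad
\overline V(\omega)=\int_\R V(t,\omega)\,dt,
\]
in operator norm on $\mathcal H_k$.
\end{Lemma}

\begin{proof}
Let $f\in\mathcal F_k$. The function $\varphi=e^{-\mu_kt}v^f$ is bounded by Lemma \ref{ends}, and \eqref{cyl} gives
\[
(\p_t+\mu_k+\mu_j)(\p_t+k-j)\Pi_j\varphi=\Pi_j(V\varphi),\qquad j\geq1.
\]
The first factor has the fundamental solution $1_{t>0}e^{-(\mu_k+\mu_j)t}$, of $L^1$ norm at most $\mu_k^{-1}$. For the second factor we take $1_{t>0}e^{(j-k)t}$ if $j\leq k$ and $-1_{t<0}e^{(j-k)t}$ if $j>k$. The convolution $E_j$ of the two satisfies $|E_j|\leq\mu_k^{-1}$, and
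\[
E_k(t)=1_{t>0}\,\frac{1-e^{-2\mu_kt}}{2\mu_k}.
\]
Now $\Pi_j\varphi-E_j*\Pi_j(V\varphi)$ is a bounded solution of the homogeneous equation. It vanishes for $j\neq k$. For $j=k$ it is constant, and letting $t\to-\infty$ shows that it equals $Y^-f$.

Put $N=\int\|V(t,\cdot)\|_{L^\infty}\,dt$. Orthogonality and Minkowski's inequality give
\[
\sup_t\|\varphi(t)-Y^-f\|\leq\frac1{\mu_k}\int\|V\varphi\|\,dt
\leq\frac N{\mu_k}\sup_t\|\varphi(t)\|.
\]
If $\mu_k\geq2N$, it follows that
\begin{equation}\label{apriori}
\sup_t\|\varphi(t)-Y^-f\|\leq\frac{2N}{\mu_k}\|Y^-f\|.
\end{equation}
In particular $Y^-f=0$ implies $u^f=0$, and so $f=0$. By \eqref{dim}, $Y^-$ is invertible. Letting $t\to+\infty$ in the component $j=k$, we get
\[
Y^+f-Y^-f=\frac1{2\mu_k}\int\Pi_k(V\varphi)\,dt .
\]
Inserting \eqref{apriori} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_spheres}]
Choose $a\in\Sigma\cap\GN$ and $b\in\Sigma\cap\GD$. In the coordinate $e^t\omega$ the sphere $\Sigma$ is a two-plane through $0$. Let $\ell=\Sigma\cap S^{n-1}$, and extend $W=\overline V_1-\overline V_2$ evenly to a continuous function on $S^{n-1}$. In polar coordinates on $\Sigma$, the integral in question equals $\int_\ell W$. By Lemmas \ref{ends} and \ref{quotient}, the norm of $\Pi_kW\Pi_k$ tends to zero.

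Write $\omega^*$ for the reflection of $\omega$ in $\{\omega_n=0\}$. By continuity we may assume that $\ell^*\neq\ell$. Let $e,e'$ be an orthonormal basis of $\Sigma$, and let $\psi_k$ be the multiple of $((e+ie')\cdot\omega)^k$ with norm one in $L^2(S^{n-1})$. The measures $|\psi_k|^2d\omega$ converge to normalized arc length on $\ell$. Since $\ell\cap\ell^*$ is finite, $\int|\psi_k(\omega)\psi_k(\omega^*)|\,d\omega\to0$. The functions $Y_k(\omega)=\psi_k(\omega)-\psi_k(\omega^*)$ lie in $\mathcal H_k$ and have bounded norms. Therefore
\[
0=\lim_{k\to\infty}\int_{S_+}W|Y_k|^2\,d\omega=\frac1{2\pi}\int_\ell W.\qedhere
\]
\end{proof}

\section{Proofs of the results in the ball}\label{sec_proofs}

We first prove that (ii) implies (i) in Theorem \ref{thm_ball}. Assume (ii), so that $n\geq3$. Let $q_1,q_2$ have the same data, and let $q$ be the extension of $q_1-q_2$.

Let $\mathcal K$ be the closed cone of all functions $L(y)=s|y|^2+\xi\cdot y+s'$ with $L\geq0$ on $\GD$ and $L\leq0$ on $\GN$. M\"obius maps preserve this form of function up to positive factors.

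By (ii), some point $z$ is a convex combination, with positive weights, of points of $\overline{\GD}$, and also of points of $\overline{\GN}$. The closures are disjoint, so $z\notin\p B$ and each combination involves at least two points. On $\p B$ every $L\in\mathcal K$ agrees with an affine function. That function is both nonnegative and nonpositive at $z$, so it vanishes at all the points involved. Three of them determine a circle in $\p B$ on which every $L\in\mathcal K$ vanishes.

Map $B$ to $\{x_n>0\}$ so that this circle becomes the $x_1$-axis. We keep the names $q,\GD,\GN,\mathcal K$ for the transformed objects. Then
\begin{equation}\label{cone}
\text{every $L\in\mathcal K$ is a linear form with $\p_1L=0$,}
\qquad\text{and }\pm x_n\in\mathcal K.
\end{equation}

\subsection{Analytic singularities}
We use the following properties of the analytic wave front set.
\begin{itemize}
\item The usual rules for pullback, restriction and integration over compact fibers hold for real analytic maps \cite[Section 8.5]{H1}.
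\item Let $Pw=0$, where $P$ has real analytic coefficients and real principal symbol $p$. Then $\WF(w)\subset\{p=0\}$ \cite[Theorem 8.6.1]{H1}. A null bicharacteristic on which $\p_\xi p\neq0$ is either contained in $\WF(w)$ or disjoint from it \cite[Section 7]{H2}.
\end{itemize}
Given an orthogonal splitting $y=(y',y'')\in\R^3\times\R^{n-3}$, define
\begin{equation}\label{means}
w(y,r)=\frac r{4\pi}\int_{S^2}q(y'+r\omega,y'')\,d\omega,\qquad r\in\R.
\end{equation}
This function is odd in $r$. By Kirchhoff's formula, $(\p_r^2-\Delta_{y'})w=0$ and $\p_rw|_{r=0}=q$ in the sense of distributions.

\begin{Lemma}\label{wavefront}
If $(x,\xi)\in\WF(q)$, then $\xi\cdot x=0$ and one of the forms $y\mapsto\pm\xi\cdot y$ belongs to $\mathcal K$.
\end{Lemma}

\begin{proof}
Suppose that the conclusion fails at some $(x,\xi)$ with $\xi\neq0$. We show that $(x,\xi)\notin\WF(q)$. By \eqref{cone}, none of the functions
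\[
\pm\big(\xi\cdot(y-x)-s|y-x|^2\big),\qquad s\in\R,
\]
belongs to $\mathcal K$. The sets $\GD$ and $\GN$ remain connected when $x$ and $\infty$ are removed. Their images under $y\mapsto\xi\cdot(y-x)/|y-x|^2$ are thus intervals, and no number $s$ separates them. So the intervals intersect.

We obtain a hypersphere $S$ through $x$, normal to $\xi$ there, that contains points $a\in\GN$ and $b\in\GD$. By \eqref{cone}, $S\neq\{x_n=0\}$. Choose a two-sphere $\Sigma\subset S$ through $x$, $a$, $b$ and a point outside $\{x_n=0\}$. It meets this hyperplane in two distinct points without lying in it, so the intersection is transversal. Hence all two-spheres near $\Sigma$ meet both $\GD$ and $\GN$. By Proposition \ref{prop_spheres}, the integral of $q$ over each of them is zero.

The assertion to be proved is M\"obius invariant, so we may now assume that $S$ is bounded. Choose the splitting so that
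\[
\Sigma=\{|y'-y_0'|=r_0,\ y''=y_0''\}.
\]
Since $\xi$ is normal to $S$, its component $\xi'$ is a nonzero multiple of $x'-y_0'$. The function \eqref{means} vanishes near $(y_0,\pm r_0)$. The two null bicharacteristics through $(x,0;\xi,\pm|\xi'|)$ project to the lines
\[
y'=x'\mp r\xi'/|\xi'|,\qquad y''=x''.
\]
Each line passes through one of the points $(y_0,\pm r_0)$, so neither bicharacteristic meets $\WF(w)$. Restricting $\p_rw$ to the noncharacteristic hyperplane $\{r=0\}$ gives $(x,\xi)\notin\WF(q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ball}, (ii)$\Rightarrow$(i)]
We work in the half-space where \eqref{cone} holds. Fix finite points $a\in\GN$ and $b\in\GD$. Choose the splitting so that $\R^3$ contains $e_1$, $e_n$ and $b-a$, and write $\nabla'$ for the gradient along $\R^3$. Let $\Sigma_0\subset a+\R^3$ be the two-sphere with diameter $[a,b]$, and let $y_0,r_0$ be its center and radius.

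Every nonzero $L\in\mathcal K$ takes both signs on $\Sigma_0$. Indeed, either $L$ is a multiple of $x_n$, or $L(a)<0<L(b)$ because $\GD$ and $\GN$ are open in $\{x_n=0\}$. In particular $\nabla'L\neq0$, and by compactness $|\nabla L|\leq C|\nabla'L|$ on $\mathcal K$. It follows that
\[
\mathcal O=\{(y,r):\ |L(y)|<r|\nabla'L|\text{ for all }L\in\mathcal K\setminus\{0\}\}
\]
is an open convex set containing $(y_0,r_0)$.

The function $w$ in \eqref{means} is real analytic on $\mathcal O$. For if it were singular at $(y,r)\in\mathcal O$, the rules for pullback and fiber integration would give $\omega\in S^2$ and $\xi$ with
\[
\big((y'+r\omega,y''),\xi\big)\in\WF(q),\qquad \xi'\in\R\omega.
\]
Lemma \ref{wavefront} would then give a nonzero $L\in\mathcal K$ with $|L(y)|=r|\nabla'L|$, which is impossible. By Proposition \ref{prop_spheres}, $w$ vanishes near $(y_0,r_0)$. Hence $w=0$ on $\mathcal O$.

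Fix $y''$, a point $p\in\R^3$ and a unit vector $\theta\in\R^3$ with $\theta_1=\theta\cdot e_1\neq0$. Since $\p_1L=0$ for $L\in\mathcal K$,
\[
|L(p+r\theta,y'')|\leq\Big(C|(p,y'')|+r\sqrt{1-\theta_1^2}\,\Big)|\nabla'L|.
\]
Thus $((p+r\theta,y''),r)\in\mathcal O$ for large $r$. As $r\to\infty$, these spheres converge to the plane in $\R^3\times\{y''\}$ through $p$ with normal $\theta$. Since $q=O(|x|^{-4})$, the integrals converge as well. So the Radon transform of the continuous integrable function $q(\cdot,y'')$ vanishes in almost every direction, and $q=0$.
\end{proof}

\subsection{Counterexamples}
Let $n\geq2$ and suppose that (ii) fails. Then a hyperplane with some unit normal $\theta$ strictly separates $\overline{\GN}$ from $\overline{\GD}$. Use Section \ref{sec_cylinder} with $a=-\theta$ and $b=\theta$. On $\p B$ the function $t$ is an increasing function of $x\cdot\theta$. After choosing the sign of $\theta$, we have $t<t_0$ on $\GN$ and $t>t_1$ on $\GD$ for some $t_0<t_1$. For real valued $V\in C_c^\infty((t_0,t_1))$ put
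\[
q_V(x)=\frac{4\,V(t(x))}{|x+\theta|^2|x-\theta|^2}\in C^\infty(\overline B).
\]
For $\mu>0$, let $\psi$ solve $-\psi''+V\psi+\mu^2\psi=0$ with $\psi=e^{\mu t}$ for $t<t_0$. Define $T_V(\mu)$ by
\[
\psi=T_V(\mu)e^{\mu t}+R_V(\mu)e^{-\mu t},\qquad t>t_1.
\]

\begin{Lemma}\label{wall}
Suppose that $-\p_t^2+V\geq0$ on $L^2(\R)$. Then $-\Delta+q_V$ has positive first Dirichlet eigenvalue, and its data depend only on the function $T_V$.
\end{Lemma}

\begin{proof}
The quadratic form of \eqref{cyl} is at least $\mu_1^2\int v^2=\mu_1^2\int_B|\nabla t|^2u^2$. This proves the first claim. The Dirichlet Green's operator of \eqref{cyl} is $\sum_k(-\p_t^2+V+\mu_k^2)^{-1}\Pi_k$. For $t<t_0$ and $t'>t_1$, the kernel of the $k$th resolvent is
\[
\frac{e^{\mu_k(t-t')}}{2\mu_kT_V(\mu_k)},
\]
as one sees by computing the Wronskian of $\psi$ and $e^{-\mu_kt}$ for $t>t_1$. So $T_V$ determines the Green's function of $-\Delta+q_V$ on $\{t<t_0\}\times\{t>t_1\}$. Its normal derivatives give the kernel of the DN map on $\GN\times\GD$.
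\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ball}, (i)$\Rightarrow$(ii)]
Suppose that (ii) fails, and take $V\geq0$ as above with $V\not\equiv0$. Translating $V$ does not change $T_V$. By Lemma \ref{wall}, the small translates of $V$ give a one-parameter family of distinct potentials with the same data.
\end{proof}

These potentials are related by M\"obius maps that move $\GD$ and $\GN$. To exclude every diffeomorphism we use a Darboux transformation; see \cite{De}.

\begin{proof}[Proof of Theorem \ref{thm_manifold}(b)]
Caps with disjoint closures violate (ii). For $W\in C_c^\infty((t_0,t_1))$ put $V_1=W^2+W'$ and $V_2=W^2-W'$. Then
\[
-\p_t^2+V_1=-(\p_t+W)(\p_t-W),\qquad -\p_t^2+V_2=-(\p_t-W)(\p_t+W),
\]
so both operators are nonnegative. If $\psi$ is the solution above for $V_1$, then $\mu^{-1}(\p_t-W)\psi$ is the one for $V_2$. Hence $T_{V_1}=T_{V_2}$, and the potentials $q_j=q_{V_j}$ have the same data.

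Since $n/2>1$, we can choose $W_0$ so that the positive and negative parts of $W_0'$ have different $L^{n/2}$ norms. Take $W=\delta W_0$ with $\delta>0$ small. Then the M\"obius invariant quantities
\begin{equation}\label{invariant}
\int_B\max(q_j,0)^{n/2}\,dx=|S_+|\int_\R\max(V_j,0)^{n/2}\,dt,\qquad j=1,2,
\end{equation}
are different.

For small $\eps>0$ there are smooth positive solutions of
\[
(-\Delta+q_j)\phi_j+\lambda\,\eps^{\frac4{n-2}}\phi_j^{\frac{n+2}{n-2}}=0,\qquad \phi_j|_{\p B}=1.
\]
For $\eps=0$ this follows from Lemma \ref{wall} and the maximum principle. For small $\eps$ it follows from the implicit function theorem in $C^{2,1/2}(\overline B)$ and elliptic regularity.

Let $g_0$ be the Euclidean metric. Then $(g_0,q_j)_{\eps\phi_j}=(g_j,-\lambda)$, where $g_j=(\eps\phi_j)^{4/(n-2)}g_0$. By \eqref{gauge}, both sets of data are multiplied by $\eps^2$, so they still agree.

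If \eqref{equiv} held for the pairs $(g_j,-\lambda)$, it would hold for the pairs $(g_0,q_j)$ with another $c$. By Liouville's theorem $F$ would be a M\"obius map of $B$, and we would have $q_1=|F'|^2q_2\circ F$. This contradicts \eqref{invariant}.
\end{proof}

\appendix
\section{Density}

The following Runge type fact is standard. The triple need only be smooth, and $X$ and $e^f$ are as in Section \ref{sec_boundary}.

\begin{Lemma}\label{density}
Let $D'\subset\p M$ be nonempty and open, and let $x,x'\in X\setminus\overline{D'}$ be distinct. The maps
\[
f\mapsto\big(e^f(x),e^f(x')\big)\in\R^2,\qquad
f\mapsto\big(e^f(x),de^f(x)\big)\in\R\oplus T_x^*X,
\]
defined on $C_c^\infty(D')$, are surjective.
\end{Lemma}

\begin{proof}
Otherwise there is a nonzero distribution $\eta$ on $X$, of order at most one and supported in $E=\{x,x'\}$, that annihilates every $e^f$. If $X=\Int M$, let $v$ solve $Pv=\eta$ with zero boundary values. If $X=\p M$, let $v$ solve $Pv=0$ with boundary values $\eta$; see \cite[Chapter 2]{LM}. In both cases $v$ is smooth on $M\setminus E$ and vanishes on $D'$. Green's formula gives
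\[
\int_{\p M}f\,\p_\nu v\,dS=\pm\langle\eta,e^f\rangle=0,\qquad f\in C_c^\infty(D').
\]
By unique continuation, $v=0$ on $M\setminus E$.

If $X=\p M$, then $v=0$ in the interior, so its trace $\eta$ is zero. If $X=\Int M$, then $v$ is a finite sum of derivatives of Dirac masses. Unless $v=0$, the distribution $Pv=\eta$ would have order at least two. In either case $\eta=0$, a contradiction.
\end{proof}

\begin{thebibliography}{DKN19b}

\bibitem[BQ87]{BQ} J. Boman and E. T. Quinto, \emph{Support theorems for real-analytic Radon transforms}, Duke Math. J. 55 (1987), 943--948.

\bibitem[CLLT26]{CLLT} C. I. C\^arstea, T. Liimatainen, Y.-H. Lin and W. Trad, \emph{The conformal Poisson embedding method for the anisotropic Calder\'on problem with a potential}, arXiv:2610.13592.

\bibitem[CJLT26]{CJLT} L. Chen, Y. Jiang, H. Liu and L. Tao, \emph{Determining Schr\"odinger potentials on Riemannian manifolds}, arXiv:2609.18711.

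\bibitem[DKN19a]{DKN1} T. Daud\'e, N. Kamran and F. Nicoleau, \emph{Non-uniqueness results for the anisotropic Calder\'on problem with data measured on disjoint sets}, Ann. Inst. Fourier 69 (2019), 119--170.

\bibitem[DKN19b]{DKN2} T. Daud\'e, N. Kamran and F. Nicoleau, \emph{On the hidden mechanism behind non-uniqueness for the anisotropic Calder\'on problem with data on disjoint sets}, Ann. Henri Poincar\'e 20 (2019), 859--887.

\bibitem[De78]{De} P. Deift, \emph{Applications of a commutation formula}, Duke Math. J. 45 (1978), 267--310.

\bibitem[GU01]{GU} A. Greenleaf and G. Uhlmann, \emph{Local uniqueness for the Dirichlet-to-Neumann map via the two-plane transform}, Duke Math. J. 108 (2001), 599--617.

\bibitem[H\"o71]{H2} L. H\"ormander, \emph{Uniqueness theorems and wave front sets for solutions of linear differential equations with analytic coefficients}, Comm. Pure Appl. Math. 24 (1971), 671--704.

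\bibitem[H\"o90]{H1} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, 2nd ed., Springer, 1990.

\bibitem[IUY11]{IUY} O. Imanuvilov, G. Uhlmann and M. Yamamoto, \emph{Inverse boundary value problem by measuring Dirichlet data and Neumann data on disjoint sets}, Inverse Problems 27 (2011), 085007.

\bibitem[Is07]{Is} V. Isakov, \emph{On uniqueness in the inverse conductivity problem with local data}, Inverse Probl. Imaging 1 (2007), 95--105.

\bibitem[KS14]{KS} C. Kenig and M. Salo, \emph{Recent progress in the Calder\'on problem with partial data}, Contemp. Math. 615 (2014), 193--222.

\bibitem[KSU07]{KSU} C. Kenig, J. Sj\"ostrand and G. Uhlmann, \emph{The Calder\'on problem with partial data}, Ann. of Math. 165 (2007), 567--591.

\bibitem[LLS16]{LLS} M. Lassas, T. Liimatainen and M. Salo, \emph{The Calder\'on problem for the conformal Laplacian}, arXiv preprint, December 2016.

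\bibitem[LO14]{LO} M. Lassas and L. Oksanen, \emph{Inverse problem for the Riemannian wave equation with Dirichlet data and Neumann data on disjoint sets}, Duke Math. J. 163 (2014), 1071--1103.

\bibitem[LTU03]{LTU} M. Lassas, M. Taylor and G. Uhlmann, \emph{The Dirichlet-to-Neumann map for complete Riemannian manifolds with boundary}, Comm. Anal. Geom. 11 (2003), 207--221.

\bibitem[LU01]{LaU} M. Lassas and G. Uhlmann, \emph{On determining a Riemannian manifold from the Dirichlet-to-Neumann map}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001), 771--787.

\bibitem[LU89]{LeU} J. M. Lee and G. Uhlmann, \emph{Determining anisotropic real-analytic conductivities by boundary measurements}, Comm. Pure Appl. Math. 42 (1989), 1097--1112.

\bibitem[LM72]{LM} J.-L. Lions and E. Magenes, \emph{Non-homogeneous boundary value problems and applications I}, Springer, 1972.

\bibitem[MN57]{MN} C. B. Morrey and L. Nirenberg, \emph{On the analyticity of the solutions of linear elliptic systems of partial differential equations}, Comm. Pure Appl. Math. 10 (1957), 271--290.

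\bibitem[Op26]{OAI} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, 2026, github.com/openai/math.

\bibitem[We77]{We} A. Weinstein, \emph{Asymptotics of eigenvalue clusters for the Laplacian plus a potential}, Duke Math. J. 44 (1977), 883--892.

\end{thebibliography}

\end{document}
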